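\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,a4wide}
\usepackage[colorlinks]{hyperref}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\OO}{\mathcal O}
\newcommand{\KK}{\mathcal K}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\FF}{\mathcal F}
\newcommand{\EE}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\DD}{\mathcal D}
\newcommand{\aaa}{\mathfrak a}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\GSpin}{\operatorname{GSpin}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\As}{\operatorname{As}}
\newcommand{\Res}{\operatorname*{Res}}
\newcommand{\val}{\operatorname{val}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\sprod}[2]{\langle #1,#2\rangle}

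\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title{Intertwining periods and functoriality for Galois periods of classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K/k$ be a quadratic extension of number fields and $H$ a classical group over $k$. We show that if a cuspidal automorphic representation of $H(\A_K)$ with a generic Arthur parameter has a nonzero period over $H(\A_k)$, then its parameter descends to $k$, with the sign predicted by Prasad. There is no local hypothesis, $H$ need not be quasi-split and the representation need not have a Whittaker model. In particular, this proves a global conjecture of Matringe and Offen. When the parameter is cuspidal and $H$ is not even orthogonal, we also show that the unramified part of the period is a sum of at most two Euler products.
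\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K/k$ be a quadratic extension of number fields with Galois involution $\sigma$ and let $H$ be a connected reductive group over $k$. A cuspidal automorphic representation $\pi$ of $H(\A_K)$ is $H$-distinguished if the period integral over $H(k)\backslash H(\A_k)$ is not identically zero on $\pi$. One expects such a representation to arise by quadratic base change from a second $k$-form $H^{\rm op}$ of $H$. This idea goes back to Jacquet and Ye \cite{JY}. Its precise local form is due to Prasad \cite{P}, who found that the period must be twisted by a quadratic character $\omega$. In this paper we study the global problem when $H$ is a classical group.

For $H=\GL_n$ the period is detected by a pole of the Asai $L$-function \cite{F,FZ}, and the case $H=\SL_n$ is reduced to this one in \cite{AP,AM}. For a unitary group that splits over $K$ the problem was solved with the relative trace formula \cite{J,FLO}. For the other classical groups less is known. Lu obtained local results in small rank \cite{Lu}. Matringe and Offen \cite{MO} proved that a generic distinguished $\pi$ on the split group $\SO_{2n+1}$ is conjugate self-dual. They also conjectured \cite[Conjecture 2]{MO} that if $\pi$ is a globally generic distinguished representation of a quasi-split classical group, and its transfer to the general linear group is cuspidal, then this transfer is distinguished.

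Our main result, Theorem \ref{thm main}, proves this conjecture in a stronger form. We allow any symplectic, special orthogonal or unitary group $H$ (a unitary group being not split by $K$). We allow any cuspidal $\pi$ whose transfer is a sum $\tau_1\boxplus\dots\boxplus\tau_t$ of distinct unitary cuspidal representations of the appropriate type. We show that if $\pi$ is distinguished then this sum is conjugate self-dual and that each conjugate self-dual $\tau_i$ is distinguished. For the $\omega$-twisted period it follows that the parameter of $\pi$ is a base change (Corollary \ref{cor bc}).

Our second result concerns the period itself. At an inert place an unramified representation usually has many invariant linear forms, so there is no formal reason for the period to factor. Theorem \ref{thm euler} shows that if the transfer is cuspidal, and $H$ is not even orthogonal, then away from finitely many places the period is a sum of at most two Euler products. They are indexed by the two descents of the transfer, as the formalism of Sakellaridis and Venkatesh \cite{SV} suggests.

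Conjugate self-duality can be read from the Satake parameters. The content of Theorem \ref{thm main} is a sign, and an unramified conjugate self-dual representation often has both signs. We detect the sign with the intertwining periods of \cite{JLR,LR}. Let $\tau_0$ be a conjugate self-dual constituent of the transfer. It has two descents $\beta$ and $\beta'$, which differ by a quadratic twist. An intertwining period built from the period of $\pi$ and a unitary period of $\tau_0$ gives a Dirichlet series. It is obtained by applying a linear form, about which we know very little, to a formal Euler product $\EE(s,\beta)$. The product $\EE(s,\beta)\EE(s,\beta')$, however, does not involve this linear form. It is a quotient of Rankin--Selberg $L$-functions with a pole at $s=1$.

We therefore induce from \emph{two} copies of $\tau_0$. This gives a Dirichlet series in two variables whose restriction to the diagonal has a pole at $(1,1)$. We deduce that it has a pole along one of the lines $s_1=1$, $s_2=1$. The residue is an invariant linear form on a representation that is small at every unramified place, because it comes from the residual spectrum. At an inert place we compare its Jacquet module with the asymptotics of relative spherical functions, and find that $\beta$ must be self-dual there in the appropriate sense. This determines the sign.

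Section \ref{s sph} contains the unramified theory and Section \ref{s int} the intertwining periods. The main results are stated in Section \ref{s statement} and proved in Section \ref{s proof}. In Section \ref{s bc} we draw the consequences for functoriality. We do not use the endoscopic classification.

We do not prove the converse of Theorem \ref{thm main} and we do not treat non-generic Arthur parameters. In the even orthogonal case we do not determine the central character of the descent.

\section{Notation and preliminaries}

\subsection{Classical Galois pairs}
Let $k'$ be either $k$ or a quadratic extension of $k$ other than $K$, and let $c$ generate $\operatorname{Gal}(k'/k)$. Set $K'=Kk'$. Extend $\sigma$ to $K'$ trivially on $k'$, and $c$ trivially on $K$. Let $k''$ be the fixed field of $\sigma c$. Thus $k''=k$ if $k'=k$. We write $\A=\A_k$ and denote by $\eta$, $\eta'$ and $\eta''$ the quadratic characters of $K/k$, $K'/k'$ and $K'/k''$.

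Let $V\neq0$ be a non-degenerate symplectic or quadratic space over $k'=k$, or a non-degenerate hermitian space over $k'\ne k$. Let $H$ be the identity component of its isometry group. In the quadratic case we assume that $\dim V\ge2$ and that $H_K$ is not a split torus. Let $m$ be the dimension of the standard representation of the dual group.

Set $b_H=-$ in the odd orthogonal and even unitary cases and $b_H=+$ otherwise. Prasad's character $\omega$ of $H(\A)$ is computed in \cite[Appendix A]{MO}. It is trivial if $b_H=+$. In the odd orthogonal case it is $\eta$ composed with the spinor norm. In the even unitary case it is $h\mapsto\eta'(a)$, where $\det h=a/a^c$.

\subsection{Generic parameters}\label{ss par}
For a representation $\tau$ of a general linear group over $K'$ or $k''$ write $\tau^\dagger=(\tau^c)^\vee$. If $k'=k$ let $r^+=\Sym^2$ and $r^-=\wedge^2$. Otherwise let $r^\pm$ be the two Asai representations for $K'/K$, or for $k''/k$. A unitary cuspidal $\tau$ is \emph{of type $b$} if the partial $L$-function $L(s,\tau,r^b)$ has a pole at $s=1$. In that case $\tau^\dagger\simeq\tau$.

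We say that an irreducible cuspidal representation $\pi$ of $H(\A_K)$ has the \emph{generic parameter} $\tau=\tau_1\boxplus\dots\boxplus\tau_t$ if the following two conditions hold.
\begin{itemize}
\item The $\tau_i$ are distinct unitary cuspidal representations of $\GL_{d_i}(\A_{K'})$ of type $b_H$, with $\sum d_i=m$.
\item At almost all places, the Satake parameter of $\tau$ is the image of that of $\pi$ under the standard representation.
\end{itemize}
Every globally generic $\pi$ has a generic parameter if $H$ is not a torus \cite{CPSS}. \emph{We fix $\pi$ with a generic parameter $\tau$ throughout.}

By \cite{LRS} there is $\vartheta<1/2$ such that the Satake eigenvalues of the finitely many unitary cuspidal representations of general linear groups that occur below have absolute value in $[q^{-\vartheta},q^{\vartheta}]$. Here $q$ is the size of the residue field.

\subsection{Symmetric spaces and theta series}\label{ss theta}
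Outside the odd orthogonal case let $G=H_K$, $Z=1$, $\epsilon=0$ and $g^*=\sigma(g)^{-1}$. In the odd orthogonal case let $G=\GSpin(V_K)$, let $Z\simeq\mathbb G_m$ be its center, fix $\epsilon\in\{0,1\}$ and let $g^*$ be the Clifford transpose of $\sigma(g)$. Automorphic forms on $G$ are always trivial on $Z$, and $[G]=Z(\A_K)G(K)\backslash G(\A_K)$. The period that we study is
\[
\PP(\varphi)=\int_{H(k)\backslash H(\A)}\varphi(h)\,\omega(h)^\epsilon\,dh,\qquad\varphi\in\pi.
\]

Let $S=\{x\in G:x^*=x\}$. It is a $k$-variety with the right action $x\cdot g=g^*xg$. We write $R$ for right translation. For $\Phi\in C_c^\infty(S(\A))$ set
\[
\Phi^\epsilon(x)=\int_{Z(\A)}\Phi(zx)\eta(z)^\epsilon dz,\qquad
\theta_\Phi(g)=\sum_{x\in Z(k)\backslash S(k)}\Phi^\epsilon(x\cdot g).
\]
Then $\theta_\Phi$ is a function of uniform moderate growth on $[G]$. The stabilizer of $1\in Z\backslash S$ in $Z\backslash G$ is $H$. By the Hasse principle for $H$, the adelic orbit of $1$ contains a single rational orbit. If $\Phi$ is supported on this adelic orbit, we therefore have
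\begin{equation}\label{eq unfold}
\int_{[G]}\theta_\Phi\,\varphi=\int_{H(\A)\backslash H(\A_K)}\Phi^\epsilon(g^*g)\,\PP(R(g)\varphi)\,dg.
\end{equation}

\subsection{A larger group}\label{ss larger}
Fix $d\ge1$. Let $V^+$ be the sum of $V$ and $2d$ hyperbolic planes with standard bases $(v_j,v_j')$, and define $G^+$ from $V^+$ as above. Let $P=M\ltimes U$ be the stabilizer of the flag $\langle v_1,\dots,v_d\rangle\subset\langle v_1,\dots,v_{2d}\rangle$. Thus
\[
M(K)=\GL_d(K')\times\GL_d(K')\times G(K).
\]
Let $x_0$ be the isometry that is trivial on $V$ and exchanges $v_j$ and $v_j'$. In the symplectic case we take instead $v_j\mapsto\imath v_j'$ and $v_j'\mapsto-\imath^{-1}v_j$, where $\imath\in K^\times$ and $\sigma(\imath)=-\imath$.

On $G^+$ we let $*$ be the anti-involution of \S\ref{ss theta} composed with conjugation by $x_0$. Then $P^*$ is opposite to $P$, and on $M$ we have
\[
(a_1,a_2,g)^*=({}^ta_1^{\sigma c},{}^ta_2^{\sigma c},g^*).
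\]
Define $S^+$ and its theta series with respect to this anti-involution. Then $S^+\cap M=Y\times Y\times S$, where $Y$ is the space of invertible hermitian matrices of size $d$ for $K'/k''$. The map $(x,u)\mapsto x\cdot u$ identifies $(S^+\cap M)\times U$ with the open set $S^+\cap P^*P$.

\section{Spherical functions for unramified Galois pairs}\label{s sph}

Results like Propositions \ref{prop transform} and \ref{prop formula} are due to Hironaka for hermitian matrices \cite{H}. Other cases are in \cite{O1,HK}, and closely related formulas are in \cite{LY,Sa}. We need them for all classical pairs, so we give a uniform proof.

\subsection{The set up}
In this section $E/F$ is an unramified quadratic extension of $p$-adic fields, $q$ is the size of the residue field of $F$ and $\varpi$ is a uniformizer of $F$. Let $G$ be a split reductive group over $\OO_E$ with an $E/F$-antilinear anti-involution $*$. Let $B=TN$ be a Borel subgroup such that $B\cap B^*=T$. Set $\KK=G(\OO_E)$ and let $S$ be the set of $*$-fixed elements of $G(E)$.

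The map $*$ induces an involution of $X_*(T)$ that preserves the positive coroots. Let $\Lambda$ be its fixed lattice and $W$ its centralizer in the Weyl group. An element $x$ of $S\cap B^*B$ is uniquely of the form $n^*tn$ with $n\in N(E)$ and $t\in T(E)\cap S$. We write $\val(x)\in\Lambda$ for the valuation of $t$.

To each $*$-orbit of positive coroots, with sum $a\in\Lambda$, attach a factor $c_a$ as follows:
\[
c_a=\begin{cases}
(1-q^{-2}e^a)/(1-e^a)&\text{if the orbit has two elements,}\\
(1+q^{-1}e^a)/(1-e^a)&\text{if it is one coroot of the form }\alpha+\alpha^*,\ \alpha\text{ a coroot,}\\
(1-q^{-1}e^a)/(1+e^a)&\text{otherwise.}
\end{cases}
\]
Let $\operatorname{Fr}$ be the pinned automorphism of the dual group defined by $*$. It acts by $-1$ on the root spaces of the second kind and by $1$ on those of the third. As a function of $\psi\in\operatorname{Hom}(\Lambda,\C^\times)$, the product $\mathbf c$ of these factors is therefore
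\begin{equation}\label{eq c}
\mathbf c(\psi)=\frac{\det(1-q^{-1}\psi\operatorname{Fr}\mid\widehat{\mathfrak n})}{\det(1+\psi\operatorname{Fr}\mid\widehat{\mathfrak n})}
=\frac{L(0,\psi,\widehat{\mathfrak n}\otimes\eta_{E/F})}{L(1,\psi,\widehat{\mathfrak n})}.
\end{equation}

Fix a unitary character $\xi$ of $\Lambda$ such that, for simple coroots $\alpha$, we have $\xi(\alpha)=-1$ if $\alpha^*=\alpha$ and $\xi(\alpha+\alpha^*)=1$ otherwise. The \emph{base change} of $\psi$ is the character $\psi_E(\mu)=(\xi\psi)(\mu+\mu^*)$ of $X_*(T)$. The map $\psi\mapsto\psi_E$ is finite and $W$-equivariant. It makes
\[
\ZZ=\C[\Lambda]^W
\]
a finite algebra over the spherical Hecke algebra of $G(E)$.

\subsection{The spherical transform}
For $\Phi\in C_c^\infty(S)^\KK$ consider the formal series
\[
\mathbf F(\Phi)=\sum_{\lambda\in\Lambda}q^{-\sprod\rho\lambda}\xi(\lambda)\,e^\lambda\int_{N(E)}\Phi(\varpi^\lambda\cdot n)\,dn.
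\]
Up to a positive constant, its value at $\psi$ is
\begin{equation}\label{eq F}
\int_S\Phi(x)\,(q^\rho\xi\psi)(\val x)\,dx,
\end{equation}
which converges if $\abs{\psi(a)}$ is small for all $a$. The map $\mathbf F$ is equivariant for the spherical Hecke algebra.

\begin{proposition}\label{prop transform}
The map $\FF(\Phi)=\mathbf F(\Phi)/\mathbf c$ is a bijection from $C_c^\infty(S)^\KK$ to $\ZZ$. It sends the characteristic function of $S\cap\KK$ to $1$.
\end{proposition}

\begin{proof}
Let $\lambda\in X_*(T)$ be antidominant. If $S$ meets $\KK\varpi^\lambda\KK$ then $\lambda\in\Lambda$. The intersection is then a single $\KK$-orbit by Lang's theorem, since the stabilizer of $\varpi^\lambda$ in $\KK\times\KK$ is connected. Let $\Phi_\lambda$ be its characteristic function. The series $\mathbf F(\Phi_\lambda)$ is supported on $\lambda+Q_+$, where $Q_+$ is the monoid generated by the positive coroots, and its coefficient at $\lambda$ is nonzero.

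Suppose first that $*$ is transitive on the simple coroots, and let $a$ be their sum. We claim that $\mathbf F(\Phi_\lambda)/\mathbf c\in\ZZ$. By \eqref{eq F}, $\mathbf F(\Phi_\lambda)$ is proportional to
\[
e^\lambda\sum_{j\ge0}p_jX^j,\qquad X=q^{\sprod\rho a}\xi(a)e^a,
\]
where $p_j$ is the measure of the set of $g\in\KK$ with $\val(\varpi^\lambda\cdot g)=\lambda+ja$. We may therefore assume that $G$ is adjoint. For $\mu\in X_*(T)$ antidominant, a Hecke operator takes $\Phi_\lambda$ to a nonzero multiple of $\Phi_{\lambda+\mu+\mu^*}$ plus lower terms. So it is enough to consider $\lambda=0$ and, in type $A_1$, also $\lambda=-a/2$.

In type $A_1\times A_1$ the space $S$ is $\operatorname{PGL}_2(E)$, and the claim is the Gindikin--Karpelevich formula.

In type $A_1$ we have $X=-qe^a$, and $j$ is the valuation of a binary hermitian form at a point of $\mathbb P^1(\OO_E)$. For a unimodular form the set $j\ge1$ has measure $(q+1)/(q^2+1)$, and each further step divides the measure by $q$. Thus $\sum p_jX^j$ is proportional to $(1+q^{-2}X)/(1-q^{-1}X)=\mathbf c$. For the form $\operatorname{diag}(1,\varpi)$ it is proportional to $1+q^{-2}X=(1+e^a)\mathbf c$.

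In type $A_2$ we have $X=q^2e^a$. For a flag $(l\subset p)$ in $\OO_E^3$, the integer $j$ is the valuation of the pairing of the conjugate line $\bar l$ with an equation of $p$. Write $j=j_1+j_2$, where $j_1$ is maximal such that $\bar l\equiv l$ modulo $\varpi^{j_1}$. Given $l$, the integer $j_2$ is the valuation of a primitive linear form on $\mathbb P^1(\OO_E)$. The sets $j_1\ge1$ and $j_2\ge1$ have measures $1/(q^2-q+1)$ and $1/(q^2+1)$, and each further step divides the measure by $q^2$. Thus $\sum p_jX^j$ is proportional to
\[
\frac{1+q^{-3}X}{1-q^{-2}X}\cdot\frac{1-q^{-4}X}{1-q^{-2}X}=\mathbf c.
\]
This proves the claim.

In general, fix an orbit of simple coroots with sum $a$ and Levi subgroup $L$. Integrate $\Phi$ over the unipotent radical of $LB$, and restrict the result to the elements of $S\cap L$ on which the rational characters of $L$ have given valuations. This gives a compactly supported function. By the claim, the part of $\mathbf F(\Phi)$ on each line parallel to $a$ is the factor $\mathbf c$ of $L$ times a Laurent polynomial invariant under the reflection $s_a$. The remaining factors of $\mathbf c$ are permuted by $s_a$.

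It follows that the coefficients of $\mathbf F(\Phi_\lambda)/\mathbf c$ are $W$-invariant. A $W$-invariant subset of $\lambda+Q_+$ is finite, and for $\lambda=0$ it is contained in $\{0\}$. Hence $\FF(\Phi_\lambda)\in\ZZ$ and $\FF(\Phi_0)=1$. Bijectivity follows by triangularity.
\end{proof}

If $E=F\times F$ and $G$ is unramified then $S\simeq G(F)$. We take $\xi=1$ and let $\FF$ be the Satake transform. The identity $\mathbf F=\mathbf c\,\FF$, with $\mathbf c$ the right hand side of \eqref{eq c}, is then the Gindikin--Karpelevich formula.

In either case let $P=M\ltimes U$ be a standard parabolic subgroup with $M^*=M$, and write $\mathbf c=\mathbf c_M\mathbf c_U$. For $x\in S\cap M$ set $\Phi^P(x)=\delta_P(x)^{1/4}\int_{U(E)}\Phi(x\cdot u)\,du$. Integration in stages gives the identity of formal series
\begin{equation}\label{eq descent}
\FF_M(\Phi^P)=\FF(\Phi)\,\mathbf c_U.
\end{equation}

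\subsection{Exponents}
Give $S\cap\KK$ measure one. By Proposition \ref{prop transform}, the $\KK$-invariant functions $f$ on $S$ correspond to the linear forms $\ell$ on $\ZZ$ by the rule $\ell(\FF\Phi)=\int_Sf\Phi$. Let $\Omega_\psi$ be the function that corresponds to evaluation at $\psi$. It is a Hecke eigenfunction with Satake parameter $\psi_E$, and $\Omega_\psi(1)=1$.

Assume again that $E$ is a field. The \emph{exponents} of a representation of finite length are the unramified characters in its normalized Jacquet module with respect to $B^*$.

\begin{lemma}\label{lem exp}
Let $f$ be a $\KK$-invariant function on $S$ that generates a representation $\Pi$ of finite length. For $\lambda\in\Lambda$ antidominant, $q^{-\sprod\rho\lambda}\xi(\lambda)^{-1}f(\varpi^\lambda)$ is a finite sum of terms $Q(\lambda)\psi(\lambda)$, where $Q$ is a polynomial and $\psi_E$ is an exponent of $\Pi$.
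\end{lemma}

\begin{proof}
Let $I$ be the Iwahori subgroup attached to $B$. If $n\in N^*\cap I$ then $\varpi^{-\lambda}(\varpi^\lambda\cdot n)$ lies in the first congruence subgroup. Hence $\varpi^\lambda\cdot n=u^*\varpi^\lambda tu$ with $u\in N(\OO_E)$ and $t=t^*\in T(\OO_E)$. Such a $t$ is of the form $t_1^*t_1$ with $t_1\in T(\OO_E)$. Thus $\varpi^\lambda\cdot I=\varpi^\lambda\cdot B(\OO_E)$.

If $\mu\in X_*(T)$ is antidominant then $\varpi^{-\mu}B(\OO_E)\varpi^\mu\subset I$. For every $I$-invariant function $f'$ we conclude that
\[
\int_If'(\varpi^\lambda\cdot i\varpi^\mu)\,di=f'(\varpi^{\lambda+\mu+\mu^*}).
\]
The space $\Pi^I$ maps isomorphically to the $T(\OO_E)$-invariants of the Jacquet module, and the operator on the left corresponds to the action of $\varpi^\mu$ (see \cite[\S2]{C}). Since the elements $\mu+\mu^*$ generate a subgroup of finite index in $\Lambda$, the lemma follows.
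\end{proof}

Let $\mathbf c_E(\psi)=\prod_{\alpha>0}\frac{1-q^{-2}\psi_E(\alpha)}{1-\psi_E(\alpha)}$, the product being over the positive coroots, and let $C=\mathbf c_E/\mathbf c$. For $p\in\C[\Lambda]$ set
\[
\mathsf S(p)=\sum_{w\in W}w(pC)\in\ZZ.
\]

\begin{proposition}\label{prop formula}
There is a constant $\kappa\neq0$ such that for all $\psi$ and all antidominant $\lambda\in\Lambda$ we have
\[
\Omega_\psi(\varpi^\lambda)=\kappa\,q^{\sprod\rho\lambda}\xi(\lambda)\,\mathsf S(e^\lambda)(\psi).
\]
In particular, $\mathsf S(1)$ is a nonzero constant.
\end{proposition}

\begin{proof}
For $\psi$ in general position $\psi_E$ is regular. A Weyl element that takes it to a $*$-invariant character then lies in $W$. By Lemma \ref{lem exp} and its proof,
\[
q^{-\sprod\rho\lambda}\xi(\lambda)^{-1}\Omega_\psi(\varpi^\lambda)=\sum_{w\in W}\sum_\chi a_\chi(w\psi)\,(\chi\cdot w\psi)(\lambda).
\]
Here $\chi$ runs over the characters of $\Lambda$ that are trivial on all $\mu+\mu^*$, the $a_\chi$ are rational functions, and we used that $\Omega_{w\psi}=\Omega_\psi$.

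Take $\psi$ deep in the domain of convergence of \eqref{eq F}. Then $\mathbf c(\psi)\Omega_\psi(\varpi^\lambda)$ is a fixed multiple of $\int_\KK(q^\rho\xi\psi)(\val(\varpi^\lambda\cdot g))\,dg$. Divide the integrand by $(q^\rho\xi\psi)(\lambda)$. It is then bounded by $1$. As $\lambda$ goes to infinity away from the walls, it tends to $(q^\rho\xi\psi)(\mu+\mu^*)$ for $g\in N^*\varpi^\mu T(\OO_E)N$. By the Gindikin--Karpelevich formula, the integral of this limit is a fixed multiple of $\mathbf c_E(\psi)$. The terms with $w\ne1$ are negligible in the limit. Hence $a_1=\kappa C$ and $a_\chi=0$ for $\chi\ne1$.
\end{proof}

Suppose that a linear form $\ell$ on a commutative algebra vanishes on an ideal of finite codimension. Its \emph{support} is the zero set of the largest such ideal. The support of $\ell(z\,\cdot)$ is contained in that of $\ell$. Evaluation at any point of the support is of the form $\ell(z\,\cdot)$. Comparing the two exponential polynomials of Lemma \ref{lem exp} and Proposition \ref{prop formula} we obtain the following.

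\begin{lemma}\label{lem support}
Let $f$ and $\Pi$ be as in Lemma \ref{lem exp} and let $\ell$ correspond to $f$. If $\psi$ is in the support of the linear form $\ell\circ\mathsf S$ on $\C[\Lambda]$, then $\psi_E$ is an exponent of $\Pi$. \qed
\end{lemma}

\subsection{Classical groups}\label{ss classical}
Suppose that $G$ is $\GL_n$ with $*$ the conjugate transpose (the \emph{linear case}), or one of the groups $\Sp_{2n}$, $\GSpin_{2n+1}$, $\SO_{2n}$, with $n\ge2$ in the last case. Let $e_j$ be the standard cocharacters. In the spin case let $e_0$ be the central cocharacter, so that the last simple coroot is $2e_n-e_0$. We choose $\xi(e_j)=\pm(-1)^j$ for the $e_j\in\Lambda$ with $j\geq 1$, with one sign for all $j$. In the spin case $\xi(e_0)=-1$.

Write $y_j=\psi(e_j)$. Set $\nu=\psi(e_0)$ in the spin case and $\nu=1$ for $\Sp_{2n}$ and $\SO_{2n}$. In the linear case the \emph{eigenvalues} of $\psi$ are the $y_j$. In the other cases they are the $y_j$ and the $\nu/y_j$, together with $1$ for $\Sp_{2n}$, and with $1$ and $-1$ for $\SO_{2n}$ when $e_n^*=-e_n$. The eigenvalues of $\psi_E$ are their squares. Set
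\[
R_\psi(u)=\varkappa(u)\prod_y\frac{1+q^{-1}u/y}{1-u/y},
\]
where $y$ runs over the eigenvalues of $\psi$. Here $\varkappa=1$ in the linear and spin cases and $\varkappa(u)=(1-u^2)/(1+q^{-1}u^2)$ otherwise.

Let $W'\subset W$ be the Weyl group of the Levi subgroup obtained by removing the first simple root. Write $C=C_1C'$, where $C'$ is the function $C$ of that Levi subgroup.

\begin{lemma}\label{lem row}
If no eigenvalue $y$ of $\psi$ satisfies $y^2=-q$, then for $p\in\C[u^{\pm1}]$ we have
\[
\sum_{w\in W/W'}w\big(p(y_1)C_1\big)(\psi)=-\frac1{1+q^{-1}}\sum_y\Res_{u=y}\ p(u)R_\psi(u)\frac{du}u.
\]
The sum is over the distinct eigenvalues.
\end{lemma}

\begin{proof}
A fixed coroot $a$ contributes $(1+q^{-1}e^a)/(1-e^a)$ to $C$, and a pair contributes $(1-q^{-2}e^a)/(1-e^a)$. Thus $C_1$ is the value at $u=y_1$ of $R_\psi(u)$ with the factor of $y_1$ omitted. For $\psi$ in general position this gives the identity term by term, since the poles at the constant eigenvalues $\pm1$ are cancelled by $\varkappa$. The right hand side is a contour integral, so the general case follows by continuity.
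\end{proof}

For $\SO_4$ we read the above Levi subgroup as $\GL_1\times\SO_2$. Thus $W'$ is always the stabilizer of the first coordinate.

\section{Intertwining periods}\label{s int}

\subsection{The set up}
We return to the global notation. Let $\tau_0$ be one of the $\tau_i$, a representation of $\GL_d(\A_{K'})$, and let $G^+$ and $P$ be as in \S\ref{ss larger}. For $s=(s_1,s_2)\in\C^2$ let $I(s)$ be the smooth normalized induction to $G^+(\A_K)$ of
\[
\tau_0\abs\det^{s_1}\otimes\tau_0\abs\det^{s_2}\otimes\pi.
\]
For an entire section $F_s\in I(s)$ let $E(F,s)$ be the Eisenstein series. (See \cite{La} for smooth sections.) We use two standard facts about it \cite[IV.1, IV.3]{MW2}.

\begin{enumerate}
\item[(E1)] The function $(s_1-1)(s_2-1)E(F,s)$ is holomorphic at $(1,1)$. Indeed, the poles of $E(F,s)$ come from the rank one intertwining operators in the variables $s_1$, $s_2$ and $s_1\pm s_2$. The first two have at most simple poles at $1$. The last two are holomorphic at $2$ and at $0$, see \cite{MW1}.
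\item[(E2)] For $\Re s_1$ large, the pole along $s_2=1$ is at most simple. The residue is a convergent Eisenstein series, induced from $\tau_0\abs\det^{s_1}$ and the residues at $s_2=1$ of the Eisenstein series of $\tau_0\abs\det^{s_2}\otimes\pi$. The latter residues are square integrable, so they generate a semisimple representation.
\end{enumerate}

At an unramified place $v$ of $k$ let $\pi_v^+$ be the irreducible spherical subquotient of $\tau_{0,v}\abs\det\rtimes\pi_v$, and set
\[
\Pi_v(s_1)=\tau_{0,v}\abs\det^{s_1}\rtimes\pi_v^+.
\]
Suppose that $F$ is spherical at $v$. By (E2), $\Res_{s_2=1}E(F,s)$ generates under $G^+(K_v)$ a representation of finite length whose irreducible subquotients occur in $\Pi_v(s_1)$.

For $\Phi\in C_c^\infty(S^+(\A))$ let $\theta^o_\Phi$ be the part of the sum $\theta_\Phi$ over the open set $S^+\cap P^*P$. The intertwining period is
\[
J(\Phi,F,s)=\int_{Z(\A_K)P(K)\backslash G^+(\A_K)}\theta^o_\Phi(g)F_s(g)\,dg.
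\]
It is a $G^+(\A_K)$-invariant pairing between $C_c^\infty(S^+(\A))$ and $I(s)$.

\subsection{Meromorphic continuation}
When there is a Galois stable minimal parabolic subgroup, the continuation is due to Lapid and Rogawski \cite{LR}. We give a direct proof for all $H$. The use of a Hecke operator to remove the divergent terms is borrowed from the regularized Siegel--Weil formula \cite{KR,I}. Let $\LL\subset\C^2$ be the union of the four lines $s_1=0$, $s_2=0$ and $s_1=\pm s_2$, and let $\wedge^T$ be Arthur's truncation operator.

\begin{proposition}\label{prop cont}
The integral $J(\Phi,F,s)$ converges absolutely for $\Re(s_1-s_2)$ and $\Re s_2$ large and has a meromorphic continuation. If $\Re s^0\notin\LL$ then there are a test function $\Phi'$ and a function $\gamma$, holomorphic at $s^0$, such that for $T$ sufficiently regular
\[
J(\Phi,F,s)=\gamma(s)\int_{[G^+]}\theta_{\Phi'}\cdot\wedge^TE(F,s).
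\]
\end{proposition}

\begin{proof}
Let $H_P:G^+(\A_K)\to\aaa=\R^2$ be the Harish-Chandra map. The leading principal minors of sizes $d$ and $2d$ are bounded on the support of $\Phi$. By the product formula, $\theta^o_\Phi(g)$ vanishes unless
\begin{equation}\label{eq cone}
\sprod{\varpi_i}{H_P(g)}\le T_0,\qquad i=1,2,
\end{equation}
where $\varpi_1,\varpi_2$ are the fundamental weights and $T_0$ depends on $\Phi$. Since $\theta_{\abs\Phi}$ has moderate growth, the convergence follows.

Let $\varphi$ be an element of $I(0)$, or of the analogous space for a Weyl conjugate of the cuspidal datum. For $\phi\in C_c^\infty(\aaa)$ set $\varphi_\phi(g)=\phi(H_P(g))\varphi(g)$. Consider the contribution to $\int\theta_\Phi\varphi_\phi$ of the $P(K)$-orbit of a rational point $x\notin P^*P$. We claim that it vanishes whenever the Fourier--Laplace transform $\widehat\phi$ vanishes on $\LL$.

The stabilizer of $x$ is the fixed group of an antilinear involution $\iota$. Let $\iota(P)=P'$, with unipotent radical $U'$. The contribution contains an inner integral of $\varphi_\phi$ over the automorphic quotient of $P_x=(P\cap P')^\iota$. The image of $P\cap U'$ in $M$ is the unipotent radical $U_1$ of a parabolic subgroup. The normal unipotent subgroup $((P\cap U')(P'\cap U))^\iota$ of $P_x$ maps onto the Weil restriction of $U_1$, as one sees after extending scalars to $K$. If $U_1\ne1$, the inner integral vanishes by cuspidality.

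If $U_1=1$ then $P$ and $P'$ have a common $\iota$-stable Levi subgroup, and $\iota$ acts on $\aaa$ as a signed permutation. It is not $-1$, because $P'$ is not opposite to $P$. On the nonzero subspace $\aaa^\iota$ we have $\delta_{P_x}=\delta_P^{1/2}$, since the roots of $U$ that are not roots of $U'$ are permuted by $-\iota$. So the inner integral depends only on the integral of $\phi$ along $\aaa^\iota$. That integral is determined by the restriction of $\widehat\phi$ to the annihilator of $\aaa^\iota$, which lies in $\LL$. This proves the claim.

Fix a place $w$ of $K$ over a place of $k$ that splits completely in $K'$, at which $H$ is split and all data are unramified. Let $t(s)$ be the Satake parameter of $I(s)$ at $w$. If $t(s)=t(s')$ then, comparing absolute values of eigenvalues, $\Re s$ and $\Re s'$ differ by a signed permutation. So $t(s^0)$ does not lie in the Zariski closed set $t(\LL)$. There is therefore a spherical Hecke operator $h$ at $w$ whose eigenvalue $\widehat h(s)$ on $I(s)$ vanishes on $\LL$ but not at $s^0$.

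Let $\Phi'=R(h^\vee)\Phi$, where $h^\vee(g)=h(g^{-1})$. If $\varphi$ is spherical at $w$ then $R(h)$ acts on $\varphi_\phi$ by multiplying $\widehat\phi$ by a Weyl translate of $\widehat h$. By the claim,
\begin{equation}\label{eq open}
\int\theta_{\Phi'}\,\varphi_\phi=\int\theta^o_{\Phi'}\,\varphi_\phi
\end{equation}
for all $\phi$.

For $\Re s$ deep in the positive chamber, \cite[Lemma 4.1]{A} expresses $\wedge^TE(F,s)$ as a sum over $P(K)\backslash G^+(K)$ and over the signed permutations $n$. The term of $n$ is $\pm M(n,s)F_s$ multiplied by the characteristic function of a cone in $H_P(g)-T$, on which it decays exponentially. For $n=1$ the cone is $\{\varpi_1\le0,\ \varpi_2\le0\}$. On each of the other cones, $\varpi_1>0$ or $\varpi_2>0$. We integrate against $\theta_{\Phi'}$ and unfold. By \eqref{eq open} and \eqref{eq cone}, for $T$ sufficiently regular the terms $n\ne1$ vanish, and the term $n=1$ equals
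\[
J(\Phi',F,s)=\widehat h(s)J(\Phi,F,s).
\]
Since $\wedge^TE(F,s)$ is a meromorphic family of rapidly decreasing functions, the proposition follows with $\gamma=1/\widehat h$.
\end{proof}

\subsection{The unramified part of the period}\label{ss mu}
Let $\Sigma$ be a sufficiently large finite set of places of $k$. For $v\notin\Sigma$, Section \ref{s sph} applies to $G^+(K_v)$, with a Borel subgroup contained in $P$, and to $M$ and $G$. Denote by $\ZZ_v^+$ and $\ZZ_v$ the algebras attached to $G^+$ and $G$, and let $\ZZ^\Sigma=\bigotimes_{v\notin\Sigma}\ZZ_v$.

Call $v\notin\Sigma$ \emph{relevant} if it is inert in $K$ and, in the unitary case, split in $k''$. At such a place we are in the situation of \S\ref{ss classical}, a unitary group giving the linear case. We choose the sign in $\xi$ independently of $v$. At the other places the spherical Hecke algebra maps onto $\ZZ_v$. In all cases we use on $M$ and $G$ the restriction of the character $\xi$ of $G^+$.

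For $\varphi\in\pi$ spherical outside $\Sigma$ and $\Phi_\Sigma\in C_c^\infty(S(k_\Sigma))$ set
\[
\mu(z)=\int_{[G]}\theta_{\Phi_\Sigma\otimes\FF^{-1}z}\ \varphi,\qquad z\in\ZZ^\Sigma.
\]
The spherical Hecke algebra of $G(K_v)$ acts on $\mu$ through $\pi_v$. Hence $\mu$ factors through a finite dimensional quotient of each $\ZZ_v$, supported on parameters whose base change is the Satake parameter of $\pi_v$. In the spin case, at an inert place, the definition of $\theta_\Phi$ shows that $e^{e_0}$ acts on $\mu$ by $\xi(e_0)(-1)^\epsilon=(-1)^{1+\epsilon}$.

\subsection{Unitary periods}
Assume from now on that $\tau_0^{\sigma c}\simeq\tau_0$. By \cite{AC}, $\tau_0$ is the base change of exactly two cuspidal representations $\beta$ and $\beta\eta''$ of $\GL_d(\A_{k''})$. We call them the \emph{descents} of $\tau_0$.

We need the factorization of unitary periods, due to Jacquet \cite{J} and to Feigon, Lapid and Offen \cite{FLO}. The unramified factors are the spherical functions of Hironaka, by Offen's work \cite{O2,O3}. (See also \cite{LO}, and \cite{MaW} for a new proof of the spherical transfer.) We use these results in the following form. Fix a nonzero factorizable $\varphi_0\in\tau_0$, spherical outside $\Sigma$. There is a nonzero continuous function $A=A_\Sigma\prod_{v\notin\Sigma}\Omega_{\beta_v}$ on $Y(\A)$ such that, for $y\in Y(k)$ and $g\in\GL_d(\A_{K'})$, the period of $R(g)\varphi_0$ over the unitary group of $y$ is $A(y\cdot g)$.

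The adelic orbits that meet $Y(k)$ are those on which $\eta''\circ\det=1$. So for $\Psi=\Psi_\Sigma\otimes\Psi^\Sigma\in C_c^\infty(Y(\A))$, with $\Psi^\Sigma$ spherical, the integral of $\theta_\Psi\,\varphi_0\abs\det^s$ over $\GL_d(K')\backslash\GL_d(\A_{K'})$ is a fixed nonzero multiple of
\begin{equation}\label{eq unitary}
\sum_{j=0,1}\FF(\Psi^\Sigma)\big(\beta\,{\eta''}^j\abs\det^s\big)\int_{Y(k_\Sigma)}\Psi_\Sigma(y)A_\Sigma(y)\,\eta''(\det y)^j\abs{\det y}^s\,dy.
\end{equation}

We take $\Sigma$ to contain an unramified place $v$ with $\beta_v\not\simeq\beta_v\eta''_v$. Then $\Omega_{\beta_v}$ and $\Omega_{\beta_v\eta''_v}$ are linearly independent, so $A_\Sigma$ is nonzero on both sets $\eta''\circ\det=\pm1$. For each sign $a$ we can therefore choose $\Psi_\Sigma^a$, supported on the set $\eta''\circ\det=a$, such that the integral in \eqref{eq unitary} equals $a^j\zeta_a(s)$, with $\zeta_a$ entire and $\zeta_a(1)\neq0$.

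With our choice of $\xi$ on the two factors $\GL_d$ of $M$, the two descents may be interchanged in \eqref{eq unitary}. In the unitary case, at the inert places that are not relevant, the parameters of both factors are also multiplied by a common sign. Neither change affects what follows, and we suppress them from the notation.

\subsection{A double Dirichlet series}
Decompose $\widehat{\mathfrak u}$ into its weight spaces for $s$. The possible weights are $s_1$, $s_2$, $s_1\pm s_2$, $2s_1$ and $2s_2$. Let $\beta_1,\beta_2$ be descents of $\tau_0$. Evaluate $\mathbf c_U$ at $(\beta_1\abs\det^{s_1},\beta_2\abs\det^{s_2},\psi)$, leaving the parameter $\psi$ of $G$ as a variable. By \eqref{eq c}, the weight $s_i$ contributes $\EE_v(s_i,\beta_i)$, where
\[
\EE_v(s,\beta)=\frac{L(s,\beta_v\eta''_v\times\psi^\vee)}{L(s+1,\beta_v\times\psi^\vee)}\ \in\ \ZZ_v[[q_v^{-s}]].
\]
The product of this factor over the two descents depends only on the base change of $\psi$:
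\begin{equation}\label{eq key}
\EE_v(s,\beta)\,\EE_v(s,\beta\eta'')=\frac{L(s,\tau_{0,v}\times\psi_E^\vee)}{L(s+1,\tau_{0,v}\times\psi_E^\vee)}.
\end{equation}

The other weights do not involve the eigenvalues of $\psi$. Their product over $v\notin\Sigma$ acts on $\mu$ by a scalar
\[
L_{\beta_1,\beta_2}(s)=\frac{L^\Sigma(s_1-s_2,\beta_1\eta''\times\beta_2^\vee)}{L^\Sigma(s_1-s_2+1,\beta_1\times\beta_2^\vee)}\ L'(s).
\]
Here $L'$ is an Euler product in $s_1+s_2$, $2s_1$ and $2s_2$. By \S\ref{ss par} it is absolutely convergent, and so has no zeros, on
\[
\DD=\{s\in\C^2:\Re s_1,\Re s_2>\tfrac12+\vartheta\}.
\]
Note that $(1,1)\in\DD$. Define the formal Dirichlet series
\[
D_{\beta_1,\beta_2}(z,s)=\mu\Big(z\prod_{v\notin\Sigma}\EE_v(s_1,\beta_1)\,\EE_v(s_2,\beta_2)\Big),\qquad z\in\ZZ^\Sigma.
\]
For $z^+\in\ZZ_v^+$ let $z^+[s]\in\ZZ_v$ be the function $\psi\mapsto z^+(\beta_1\abs\det^{s_1},\beta_2\abs\det^{s_2},\psi)$.

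\begin{proposition}\label{prop D}
Let $D=D_{\beta_1,\beta_2}$ and $z\in\ZZ^\Sigma$.
\begin{enumerate}
\item The series $D(z,s)$ converges absolutely for $\Re s_1$ and $\Re s_2$ large and continues meromorphically to $\DD$. The function $(s_1-1)(s_2-1)D(z,s)$ is holomorphic at $(1,1)$.
\item Let $v$ be relevant and suppose that $z$ has no component at $v$. Let $\Re s_1$ be large, with $s_1$ outside a discrete set. Define
\[
\ell_0(z')=\Res_{s_2=1}D(zz',s),\quad z'\in\ZZ_v,\qquad\ell(z^+)=\ell_0(z^+[s_1,1]),\quad z^+\in\ZZ_v^+.
\]
Then the function on $S^+(k_v)$ that corresponds to $\ell$ generates a representation of finite length whose exponents are exponents of $\Pi_v(s_1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
On the finite dimensional quotient of $\ZZ_{v'}$ from \S\ref{ss mu}, the factor $\EE_{v'}(s,\beta)$ is holomorphic for $\Re s>2\vartheta$. Add to $\Sigma$ the places $v'$ at which $z$ has a component. Then $D(z\,\cdot,s)$ becomes a finite combination, with coefficients holomorphic on $\DD$, of series of the same kind for the larger set and other test functions. So we may assume that $z=1$.

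Let $a=(a_1,a_2)$ be a pair of signs. By \S\ref{ss larger} there is $\Phi_\Sigma^a\in C_c^\infty(S^+(k_\Sigma))$, supported in $P^*P$, such that
\[
(\Phi_\Sigma^a)^P=\Psi_\Sigma^{a_1}\otimes\Psi_\Sigma^{a_2}\otimes\Phi_\Sigma.
\]
Let $z^+\in\ZZ_v^+$ and $\Phi^a=\Phi^a_\Sigma\otimes\FF^{-1}z^+$. On $M(\A_K)$, the constant term of $\theta^o_{\Phi^a}$ along $U$ is $\delta_P^{1/2}$ times the theta series of $(\Phi^a)^P$. Integrate the latter against $\varphi_0\abs\det^{s_1}\otimes\varphi_0\abs\det^{s_2}\otimes\varphi$. By \eqref{eq descent} and \eqref{eq unitary} the result is
\begin{equation}\label{eq Ja}
J_a(z^+,s)=\zeta_{a_1}(s_1)\zeta_{a_2}(s_2)\sum_{j_1,j_2=0,1}a_1^{j_1}a_2^{j_2}\,L_{\beta_1,\beta_2}(s)\,D_{\beta_1,\beta_2}(z^+[s],s),
\end{equation}
where in the sum $\beta_i=\beta\,{\eta''}^{j_i}$. The integral converges absolutely for $\Re(s_1-s_2)$ and $\Re s_2$ large, as in Proposition \ref{prop cont}.

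By the theorem of Dixmier and Malliavin \cite{DM}, $\Phi_\Sigma^a$ is a finite sum $\sum_iR(f_i)\Phi_i$ with $f_i\in C_c^\infty(G^+(K_\Sigma))$. Integrating $f_i$ over $P(K_\Sigma)$ against the inducing vector gives an entire section $F_i$, spherical outside $\Sigma$, and
\begin{equation}\label{eq Ji}
J_a(z^+,s)=\sum_iJ(\Phi_i\otimes\FF^{-1}z^+,F_i,s).
\end{equation}

The four equations \eqref{eq Ja} express each product $L_{\beta_1,\beta_2}D_{\beta_1,\beta_2}$ as a linear combination of the quotients $J_a/\zeta_{a_1}\zeta_{a_2}$. Take $z^+=1$. It follows that $D(1,s)$ converges absolutely at some point. Since it is a Dirichlet series in $s_1$ and $s_2$, it then converges whenever $\Re s_1$ and $\Re s_2$ are large. By \eqref{eq Ji} and Proposition \ref{prop cont} it is meromorphic on $\DD$.

Consider a component of the polar divisor of $(s_1-1)(s_2-1)D(1,s)$ that passes through $(1,1)$. By (E1) and Proposition \ref{prop cont}, near this point it lies either in the set $\Re s_1=\Re s_2$ or in the zero set of $L_{\beta_1,\beta_2}$. In both cases $s_1-s_2$ is constant on it, so it is the diagonal of $\DD$. This is impossible, since the diagonal meets the domain of convergence of $D$. This proves (1).

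In particular the pole along $s_2=1$ is at most simple, so that $\ell(z^+)=\Res_{s_2=1}D(z^+[s],s)$. Thus $\ell$ is a linear combination of the forms
\[
z^+\mapsto\Res_{s_2=1}J(\Phi_i\otimes\FF^{-1}z^+,F_i,s).
\]
In such a residue, let the components at $v$ of the test function and of the section be arbitrary. By Proposition \ref{prop cont} and (E2) the pole is still at most simple. The residue is therefore an invariant pairing between $C_c^\infty(S^+(k_v))$ and $I(s_1,1)_v$. By the same proposition, it vanishes on every vector whose Eisenstein series has residue zero. So the function on $S^+(k_v)$ attached to the spherical vector generates a quotient of the representation generated by $\Res_{s_2=1}E(F_i,s)$. This proves (2).
\end{proof}

\section{Distinction for classical Galois pairs: statement of the main results}\label{s statement}

A cuspidal representation of $\GL_d(\A_{K'})$ is \emph{$(\GL_d(\A_{k'}),\chi)$-distinguished} if its period against $\chi\circ\det$ over $\A_{k'}^\times\GL_d(k')\backslash\GL_d(\A_{k'})$ is defined and not identically zero. We omit $\chi$ when it is trivial.

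\begin{theorem}\label{thm main}
Let $\pi$ be an irreducible cuspidal automorphic representation of $H(\A_K)$ with generic parameter $\tau=\tau_1\boxplus\dots\boxplus\tau_t$. Assume that $\pi$ is $H$-distinguished or $(H,\omega)$-distinguished. Then $\tau^\sigma\simeq\tau^\vee$. Furthermore, let $i$ be such that $\tau_i^\sigma\simeq\tau_i^\vee$.
\begin{enumerate}
\item If $\pi$ is $H$-distinguished then $\tau_i$ is $\GL_{d_i}(\A_{k'})$-distinguished.
\item If $b_H=-$ and $\pi$ is $(H,\omega)$-distinguished then $\tau_i$ is $(\GL_{d_i}(\A_{k'}),\eta')$-distinguished.
\end{enumerate}
\end{theorem}

Suppose now that $\PP\ne0$, that $\tau$ is cuspidal and that $H$ is not even orthogonal. By Theorem \ref{thm main}, $\tau$ has two descents. To a descent $\beta$ we attach a family $\psi^\beta=(\psi_v^\beta)_{v\notin\Sigma}$ of points of the $\ZZ_v$ as follows. At a relevant place its eigenvalues are the Satake eigenvalues of $\beta$. At any other place it is the point whose base change is the parameter of $\pi_v$. We call $\beta$ \emph{admissible} if such a family exists. (In the symplectic case, for example, the central character of $\beta$ must be trivial.)

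\begin{theorem}\label{thm euler}
Under these assumptions, let $\Sigma$ be sufficiently large and let $\varphi\in\pi$ be spherical outside $\Sigma$. There are constants $c_\beta(\varphi)$ such that
\[
\PP(R(g)\varphi)=\sum_\beta c_\beta(\varphi)\prod_{v\notin\Sigma}\Omega_{\psi_v^\beta}(g_v^*g_v),\qquad g\in G(\A_K^\Sigma).
\]
The sum is over the admissible descents of $\tau$, of which there are at most two.
\end{theorem}

\section{Distinction for classical Galois pairs: proof of the main results}\label{s proof}

Set $e=1$ if $b_H=-$ and $\epsilon=0$, and $e=0$ otherwise. Our goal is to show that $\beta^\dagger\simeq\beta\,{\eta''}^e$.

In the next two subsections $v$ is a relevant place, $q=q_v$ and $\Re s_1$ is large. In the unitary case we identify $G^+(K_v)$ with a general linear group by choosing a place of $k''$ above $v$. Satake eigenvalues are then taken at that place, or at the place of $K'$ above it.

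\subsection{The exponents of the residual representation}
We write an exponent as the sequence of its values on $e_1,e_2,\dots$.

\begin{lemma}\label{lem residual}
Let $X$ be a Satake eigenvalue of $\tau_{0,v}$. No exponent of $\Pi_v(s_1)$ begins with $(X,\dots,X,q^2X)$, where $X$ is repeated $j\ge0$ times.
\end{lemma}

\begin{proof}
The eigenvalues of $\pi_v^+$ are those of $q^{-2}\tau_{0,v}$, of $\tau_v$ and of $q^2\tau_{0,v}$. By \S\ref{ss par} these three multisets are disjoint. If $X$ has multiplicity $n$ in $\tau_{0,v}$, then $q^{-2}X$ and $q^2X$ have multiplicity $n$ in $\pi_v^+$, and $X$ has multiplicity at least $n$.

The representation $\pi_v^+$ is a subquotient of any representation that is induced from a spherical one and has the same Satake parameter. We choose the inducing data as follows. Let $\chi$ be the character of $\GL_3$ with exponent $(q^{-2}X,X,q^2X)$. In the linear case, or if $X\ne\pm1$, take $n$ copies of $\chi$. Otherwise take $\lfloor n/2\rfloor$ copies of $\chi$.

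If in the latter case $n$ is odd, we need one more factor. Then $H$ is symplectic or even orthogonal, because a representation of type $\wedge^2$ is self-dual of even degree with trivial central character. The multiplicity of $X$ in $\tau_v$ is even, unless $H$ is symplectic and $X=1$. We add the following representation.
\begin{itemize}
\item If $H$ is symplectic and $X=1$, the trivial representation of $\Sp_2$.
\item If $H$ is even orthogonal, the character of $\SO_4$ with exponent $(q^{-2}X,X)$.
\item If $H$ is symplectic and $X=-1$, the irreducible spherical representation of $\Sp_4$ with parameter $(-q^{-2},-1)$. This is its only exponent, by Macdonald's formula \cite{C}. Indeed, no coroot takes the value $1$ on it, and on each other Weyl conjugate some positive coroot takes the value $q^2$.
\end{itemize}
All the remaining factors, including those coming from $\tau_{0,v}\abs\det^{s_1}$, are taken to be characters of $\GL_1$. Neither they nor their inverses (outside the linear case) equal $q^2X$.

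By the geometric lemma, an exponent of the induced representation is obtained as follows. Cut the exponent of each general linear factor into two pieces, reverse and invert the second piece, and shuffle all pieces together with the exponent of the classical factor. In the linear case there is no cutting. In such a sequence every entry $q^2X$ is preceded by an entry $q^{-2}X$. The lemma follows.
\end{proof}

\subsection{The local constraint}
Let $\ell_0$ and $\ell$ be as in Proposition \ref{prop D}(2). Let $\mathsf b$ and $\mathsf b^\dagger$ be the multisets of Satake eigenvalues of $\beta_2$ and $\beta_2^\dagger$ at $v$. Set $\nu=(-1)^e$.

\begin{proposition}\label{prop local}
\begin{enumerate}
\item If $\ell_0(1)\neq0$ then $\mathsf b=\nu\,\mathsf b^\dagger$.
\item Suppose that $\tau=\tau_0$ and that $H$ is not even orthogonal. Then $\ell_0$ is a multiple of evaluation at the point with eigenvalues $-\nu\,\mathsf b^\dagger$. It is zero if there is no such point.
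\end{enumerate}
\end{proposition}

\begin{proof}
Let $\psi^+$ be in the support of $\ell$. Apart from those that come from $\beta_1$, which are very large or very small, its eigenvalues are
\begin{equation}\label{eq list}
q^{-1}\mathsf b,\qquad\text{the eigenvalues of }\psi,\qquad q\,\nu\,\mathsf b^\dagger,
\end{equation}
where $\psi$ is in the support of $\ell_0$. In the spin case the value of $\nu$ was found in \S\ref{ss mu}. In the linear case it arises because $\xi(e_{n+1-j})=(-1)^{m+1}\xi(e_j)$ for $n=m+4d$. By \S\ref{ss par}, the absolute values in the three parts of \eqref{eq list} are within a factor $q^{\vartheta}$ of $q^{-1}$, $1$ and $q$. In particular, the parts are disjoint and Lemma \ref{lem row} applies.

(1) Since $\ell(1)\ne0$, there is such a point $\psi^+$. Let $\mathsf S_{\psi^+}$ be the linear form $p\mapsto\mathsf S(p)(\psi^+)$. Since $\mathsf S$ is $\ZZ_v^+$-linear, the support of $\mathsf S_{\psi^+}$ is contained in that of $\ell\circ\mathsf S$. By Lemma \ref{lem support} and Proposition \ref{prop D}, the base change of any point of this support is an exponent of $\Pi_v(s_1)$.

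We construct points of this support one coordinate at a time. Let $y$ be an eigenvalue at which $R_{\psi^+}$ has a pole. Consider the linear form
\[
g\mapsto\sum_{w\in W/W'}w(gC_1)(\psi^+)
\]
on $\C[\Lambda]^{W'}$. By Lemma \ref{lem row}, its support contains a point $(y,\psi')$. The eigenvalues of $\psi'$ are obtained from those of $\psi^+$ by removing $y$ and, outside the linear case, $\nu/y$. So there is a $W'$-invariant $g$ such that
\[
\mathsf S_{\psi^+}(gp)=\sum_{w\in W'}w(pC')(y,\psi')
\]
for all $p$. Hence any point of the support of $\mathsf S_{\psi'}$, with $y$ put in front of it, is in the support of $\mathsf S_{\psi^+}$. These supports are never empty, by Proposition \ref{prop formula}. Note that if $\varkappa(y)\ne0$, then $y$ is a pole exactly when its multiplicity as an eigenvalue exceeds that of $-y/q$.

Suppose that $\mathsf b\neq\nu\mathsf b^\dagger$. There is then an $x$ whose multiplicity $n_-$ in $\mathsf b$ is smaller than its multiplicity $n_+$ in $\nu\mathsf b^\dagger$. Outside the linear case $n_+$ is the multiplicity of $\nu/x$ in $\mathsf b$, so $x^2\neq\nu$. The eigenvalues $x/q$ and $qx$ of $\psi^+$ have multiplicities $n_-$ and $n_+$.

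As long as the multiplicity of $-x$ exceeds $n_-$, the point $-x$ is a pole, and we remove it. This does not change the multiplicities of $x/q$ and $qx$. After $j\ge0$ steps the multiplicity of $-x$ is at most $n_-$. Since $n_-<n_+$, the point $qx$ is now a pole.

The support of $\mathsf S_{\psi^+}$ therefore contains a point that begins with $(-x,\dots,-x,qx)$. Its base change begins with $(X,\dots,X,q^2X)$, where $X=x^2$ is an eigenvalue of $\tau_{0,v}$. This contradicts Lemma \ref{lem residual}.

(2) Assume that $\ell_0\ne0$. Let $\mathcal A$ be the quotient of $\ZZ_v$ by the largest ideal on which $\ell_0$ vanishes. Let $Q(u)\in\mathcal A[u]$ be the monic polynomial of degree $m$ whose roots are the eigenvalues of $\psi$. Since $H$ is not even orthogonal, its coefficients generate $\mathcal A$. The analogous polynomial for $\psi^+$ is the product of $Q$ and a polynomial with complex coefficients. Hence $z^+\mapsto z^+[s_1,1]$ maps $\ZZ_v^+$ onto $\mathcal A$.

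Let $Q_+(u)\in\C[u]$ be the monic polynomial with roots $q\nu\mathsf b^\dagger$. It also has degree $m$. By Lemma \ref{lem support}, and Lemma \ref{lem residual} with $j=0$, no point of the support of $\ell\circ\mathsf S$ begins with a root of $Q_+$.

Let $p\in\C[u^{\pm1}]$ vanish to a high order at all the other eigenvalues of the points of the support of $\ell$. Then $\ell(z^+\mathsf S(p(y_1)))=0$ for all $z^+$, so the image of $\mathsf S(p(y_1))$ in $\mathcal A$ is zero. By Proposition \ref{prop formula} for $W'$, this element is a nonzero multiple of the left hand side of Lemma \ref{lem row}. Thus the sum of the residues of $p(u)R_{\psi^+}(u)\,du/u$ at the roots of $Q_+$ vanishes in $\mathcal A$.

Near those roots, $R_{\psi^+}(u)$ is a unit times $Q(-u/q)/Q_+(u)$, and the Taylor coefficients of $p$ can be prescribed. It follows that $Q_+(u)$ divides $Q(-u/q)$ in $\mathcal A[u]$. The degrees are equal, so $Q$ is the complex polynomial with roots $-\nu\mathsf b^\dagger$. Hence $\mathcal A=\C$ and (2) follows.
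\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm main}}\label{ss end}
We first reduce the even unitary case of (2) to (1). Choose a Hecke character $\chi$ of $K'$ that is trivial on $\A_K^\times$ and restricts to $\eta'$ on $\A_{k'}^\times$. It defines an automorphic character of $H(\A_K)$ that extends $\omega$. The twist of $\pi$ by this character is $H$-distinguished and has the generic parameter $\tau\otimes\chi$. So (1) for the twist gives (2) for $\pi$. In all the remaining cases the period is the period $\PP$ of \S\ref{ss theta}.

By \eqref{eq unfold} we can choose $\Sigma$, $\varphi$ and $\Phi_\Sigma$ such that $\mu(1)\neq0$. For every $v\notin\Sigma$ the Satake parameter of $\pi_v$ is then a base change in the sense of Section \ref{s sph}. So the Satake parameters of $\tau$ above $v$ are invariant under $\sigma c$. By strong multiplicity one \cite{JS} we have $\tau^{\sigma c}\simeq\tau$. Since $\tau^\dagger\simeq\tau$, this means that $\tau^\sigma\simeq\tau^\vee$.

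Let $\tau_0=\tau_i$ satisfy $\tau_0^\sigma\simeq\tau_0^\vee$, that is, $\tau_0^{\sigma c}\simeq\tau_0$, and let $\beta$ be a descent. By \eqref{eq key}, for $\Re s$ large we have
\begin{equation}\label{eq diag}
D_{\beta,\beta\eta''}(z,(s,s))=\mu(z)\,\frac{L^\Sigma(s,\tau_0\times\tau^\vee)}{L^\Sigma(s+1,\tau_0\times\tau^\vee)}.
\end{equation}
The identity persists on the diagonal of $\DD$. The quotient of $L$-functions has a simple pole at $s=1$, by \cite{JS} and \cite{Sh1}. So $D_{\beta,\beta\eta''}(1,s)$ is not holomorphic at $(1,1)$. By Proposition \ref{prop D}(1) it has a pole along $s_1=1$ or along $s_2=1$. Since
\begin{equation}\label{eq sym}
D_{\beta_1,\beta_2}(z,(s_1,s_2))=D_{\beta_2,\beta_1}(z,(s_2,s_1)),
\end{equation}
one of the series $D_{\beta_1,\beta_2}(1,s)$ has a pole along $s_2=1$. Its residue is a nonzero meromorphic function of $s_1$.

By Proposition \ref{prop local}(1), $\beta_2^\dagger$ and $\beta_2\,{\eta''}^e$ agree above every relevant place. The places of $k''$ above the other $v\notin\Sigma$ split in $K'$, and there the two representations agree because $\tau_0^\dagger\simeq\tau_0$. We conclude that, for either descent,
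\begin{equation}\label{eq selfdual}
\beta^\dagger\simeq\beta\,{\eta''}^e.
\end{equation}

Let $\As^\pm$ be the Asai representations for $K'/k'$. For $b=\pm$ we have the factorizations of partial $L$-functions
\begin{align}
L(s,\tau_0,r^b)&=L(s,\beta,r^b)\,L(s,\beta,r^b\otimes\eta),\label{eq f1}\\
L(s,\tau_0,\As^b)&=L(s,\beta,r^b)\,L(s,\beta,r^{-b}\otimes\eta).\label{eq f2}
\end{align}
None of the four functions $L(s,\beta,r^\pm\otimes\eta^j)$ vanishes at $s=1$, by \cite{Sh1,Sh2}. Their product is $L(s,\tau_0\times\tau_0^\vee)$, so exactly one of them has a pole there. A pole of $L(s,\beta,r^\pm\otimes\eta^j)$ implies that $\beta^\dagger\simeq\beta\,{\eta''}^j$. By \eqref{eq selfdual} and \eqref{eq f1}, the one with a pole is $L(s,\beta,r^{b_H}\otimes\eta^e)$.

If $\epsilon=0$, this function is $L(s,\beta,r^+)$ or $L(s,\beta,r^-\otimes\eta)$. By \eqref{eq f2}, $L(s,\tau_0,\As^+)$ then has a pole at $s=1$. If $\epsilon=1$, it is $L(s,\beta,r^-)$, and $L(s,\tau_0,\As^-)$ has a pole. By \cite{F,FZ} these poles are equivalent to $\GL_d(\A_{k'})$-distinction and to $(\GL_d(\A_{k'}),\eta')$-distinction respectively. \qed

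\subsection{Proof of Theorem \ref{thm euler}}
Let $\tau_0=\tau$, with descents $\beta$ and $\beta'=\beta\eta''$. For $z\in\ZZ^\Sigma$ set
\[
\Xi(z;s_1,s_2)=(s_1-1)(s_2-1)\,D_{\beta,\beta'}(z,s).
\]
Apply Proposition \ref{prop local}(2) with $\beta_2=\beta'$. By \eqref{eq selfdual} we have $-\nu\mathsf b^\dagger=-\mathsf b$, and these are the eigenvalues of $\beta$. At a place that is not relevant, $\ZZ_v$ acts on $\mu$ by a character. Applying this one place at a time, and continuing analytically in $s_1$, we get
\[
\Xi(z;s_1,1)=z(\psi^{\beta})\,\Xi(1;s_1,1).
\]
By \eqref{eq sym} we also get
\[
\Xi(z;1,s_2)=z(\psi^{\beta'})\,\Xi(1;1,s_2).
\]
If a descent is not admissible then the corresponding left hand side is zero. If both are admissible then $\psi^\beta\neq\psi^{\beta'}$. In every case it follows that $\Xi(z;1,1)=0$.

Differentiate $\Xi(z;s,s)$ at $s=1$ and apply \eqref{eq diag}. We find that $\mu(z)$ is a fixed nonzero multiple of $\partial_{s_1}\Xi(z;1,1)+\partial_{s_2}\Xi(z;1,1)$. Hence $\mu$ is a linear combination of the evaluations at the admissible $\psi^\beta$ and $\psi^{\beta'}$.

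Now let $\Phi_\Sigma$ be supported on the orbit of $1$. By \eqref{eq unfold} and the definition of $\Omega_\psi$, the function
\[
g\mapsto\int_{H(k_\Sigma)\backslash H(K_\Sigma)}\Phi_\Sigma^\epsilon(g_1^*g_1)\,\PP(R(g_1g)\varphi)\,dg_1
\]
on $G(\A_K^\Sigma)$ lies in the span of the products in the theorem. This span is finite dimensional, so we may let $\Phi_\Sigma$ tend to the Dirac measure at $1$. The theorem follows. \qed

\section{On distinction and Langlands functoriality}\label{s bc}

The first consequence of Theorem \ref{thm main} is \cite[Conjecture 2]{MO}. In the unitary case we read that conjecture with the general linear groups over $K'$ and $k'$, as in the local statements of \cite{MO}.

\begin{corollary}\label{cor MO}
Let $H$ be quasi-split and let $\pi$ be a globally generic cuspidal representation of $H(\A_K)$ whose transfer $T(\pi)$ to $\GL_m(\A_{K'})$ is cuspidal.
\begin{enumerate}
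\item If $\pi$ is $H$-distinguished then $T(\pi)$ is $\GL_m(\A_{k'})$-distinguished.
\item If $\pi$ is $(H,\omega)$-distinguished then $T(\pi)$ is $(\GL_m(\A_{k'}),\chi)$-distinguished, where $\chi=1$ in the even orthogonal case and $\chi={\eta'}^{\,m-1}$ otherwise.
\end{enumerate}
\end{corollary}

\begin{proof}
By \cite{CPSS}, $T(\pi)$ is a generic parameter for $\pi$. Both $\omega$ and $\chi$ are trivial if $b_H=+$, and $\chi=\eta'$ if $b_H=-$. So the corollary is a special case of Theorem \ref{thm main}.
\end{proof}

The second consequence is a global form of the necessary condition in Prasad's conjecture. The group $H^{\rm op}$ is the split form of $H$ in the symplectic and odd orthogonal cases. In the unitary case it is the quasi-split unitary group for $k''/k$.

\begin{corollary}\label{cor bc}
Let $\pi$ be an $(H,\omega)$-distinguished cuspidal representation with generic parameter $\tau$. Then $\tau$ is the base change of an isobaric sum $\widetilde\tau$ of distinct unitary cuspidal representations of type $b_H$ over $k''$. Outside the even orthogonal case, $\widetilde\tau$ can be chosen to be the transfer of a globally generic cuspidal representation of $H^{\rm op}(\A)$.
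\end{corollary}

\begin{proof}
By Theorem \ref{thm main}, $\sigma c$ permutes the $\tau_i$. If it fixes $\tau_i$ then both $L(s,\tau_i,r^{b_H})$ and $L(s,\tau_i,\As^{b_H})$ have a pole at $s=1$. Only one of the four $L$-functions of a descent $\beta$ in \S\ref{ss end} has a pole. By \eqref{eq f1} and \eqref{eq f2} it must be the common factor $L(s,\beta,r^{b_H})$. So $\beta$ is of type $b_H$.

If $\sigma c$ does not fix $\tau_i$ then $\tau_i\boxplus\tau_i^{\sigma c}$ is the base change of the automorphic induction $\beta$ of $\tau_i$, which is cuspidal \cite{AC}. It is of type $b_H$ because
\[
L(s,\beta,r^b)=L(s,\tau_i,r^b)\,L(s,\tau_i,\As^b).
\]

Let $\widetilde\tau$ be the sum of these representations $\beta$. In the symplectic case its central character is $1$ or $\eta$. Since $m$ is odd, we can make it trivial by twisting $\widetilde\tau$ by $\eta$. The last assertion now follows from the descent theorem of Ginzburg, Rallis and Soudry \cite{GRS}.
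\end{proof}

\end{document}
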